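\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{natbib}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Sp}{\mathcal{S}_{d-1}}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Centrally symmetric sections and elliptical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that for every direction a hyperplane is chosen, continuously but otherwise arbitrarily, which cuts a convex body $K\subset\RR^d$ in a centrally symmetric set. We show for $d\ge4$ that $K$ is centrally symmetric, and that it is an ellipsoid unless an open set of the chosen hyperplanes passes through its centre. No regularity of the body or of the hyperplanes is assumed. This extends the theorem of Bianchi and Gruber on ellipsoidal sections to centrally symmetric sections, in every dimension except three. The proof is based on linear vector fields tangent to the sections, which force spherical symmetry of their slices. They leave one exceptional type of local solution, which we determine and then exclude by a global argument.
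\end{abstract}

\section{Introduction}

A convex body $K\subset\RR^d$ is called centrally symmetric if $K=2O-K$ for some point $O$. It is an ellipsoid precisely when a random vector $X$ which is uniform on $K$ is elliptically symmetric. In that case all hyperplane sections of $K$ are centrally symmetric, that is, the conditional law of $X$ given $u^\top X=t$ is symmetric for all $u$ and $t$. For $d\ge3$ the converse goes back to \citet{brunn}, see also \citet{burton}. A classical theme of geometric tomography is to find out how many of these sections are needed. A natural small family has one hyperplane for each unit vector $u\in\Sp$,
\begin{equation}\label{eq:H}
H_u=\{x\in\RR^d\mid u^\top x=\delta(u)\},
\end{equation}
where $\delta$ is continuous and each $H_u$ meets the interior of $K$. \citet{BG} proved that $K$ is an ellipsoid if all the sections $K\cap H_u$ are ellipsoids. We refer to the question of what follows if they are merely centrally symmetric as the Bianchi--Gruber problem.

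Several well-known theorems answer it for particular functions $\delta$. If the hyperplanes pass through a common point, then $K$ is centrally symmetric \citep{rogers}. If that point is not the centre, then $K$ is an ellipsoid, by the false centre theorem of \citet{APR} and \citet{larman}. \citet{olov} showed that $K$ is an ellipsoid if the hyperplanes divide its volume in a fixed ratio different from one.

When $\delta$ is odd, so that $H_u=H_{-u}$, topological methods are available. Montejano proved in this case that a strictly convex $K$ is centrally symmetric. \citet{MM}, who also report that result, obtained a ``shaken'' false centre theorem for bodies which are assumed to be symmetric. Less is known when $\delta$ is not odd. For the tangent hyperplanes of an interior ball, \citet{BL} conjectured that $K$ is an ellipsoid, and \citet{morales} confirmed this for symmetric, strictly convex bodies and suitably placed balls. Recent accounts of these and related questions are given by \citet{AZ} and \citet{zawalski}.

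\subsection{Our contributions and organization of the manuscript}

We solve the Bianchi--Gruber problem for $d\ge4$, for arbitrary convex bodies and arbitrary continuous $\delta$. In particular, $\delta$ need not be odd or differentiable, and the hyperplanes need not envelop a convex set. We do not settle the case $d=3$, to which our argument does not apply.

One step of our proof has a counterpart in the statistical literature. \citet{eaton} characterized spherical symmetry by the vanishing of conditional means, and \citet{ABH} rewrote his criterion as a family of unconditional moment equations over half-spaces in order to test it. We show that tilting a symmetric section within the family \eqref{eq:H} produces exactly these equations, for the slices of codimension one inside the section.

Three further ideas have precedents. Linear vector fields tangent to a section were obtained by differentiation in \citet{IMN}. Axes of revolution of intersecting sections were compared in \citet{BHJM}. The gluing of quadrics along hyperplanes is classical in characterizations of the ellipsoid.

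In Section \ref{sec:local} we state the main result, derive the moment equations and find the local form of the non-ellipsoidal solutions. In Section \ref{sec:global} we pass to the whole family of hyperplanes. Section \ref{sec:ex} contains examples which show that the result is sharp and that it has no local version. All proofs are collected in an Appendix.

\section{The characterization of ellipsoids}\label{sec:local}

Throughout, $d\ge4$, $K\subset\RR^d$ is a convex body, and we assume the following.
\begin{quote}
(S) The function $\delta:\Sp\to\RR$ is continuous, each $H_u$ in \eqref{eq:H} meets the interior of $K$, and each section $C_u=K\cap H_u$ is centrally symmetric.
\end{quote}
The section $C_u$ and its centre $c(u)$ depend continuously on $u$. Condition (S) is preserved by affine changes of coordinates, and by replacing $\delta(u)$ with $-\delta(-u)$. We write $\partial C$ for the relative boundary of a section and $h_A$ for the support function of a set $A$.

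\begin{theorem}\label{th:main}
Under (S) the following statements hold.
\begin{enumerate}
\item[(a)] $K$ is centrally symmetric, with centre $O$ say.
\item[(b)] If $O\notin H_u$, then $C_u$ is an ellipsoid, or the part of $K$ between $H_u$ and $2O-H_u$ is a cylinder.
\item[(c)] If $K$ is not an ellipsoid, then $O\in H_u\cap H_{-u}$ for all $u$ in a non-empty open subset of $\Sp$.
\end{enumerate}
\end{theorem}

Part (c) has an immediate consequence.

\begin{cor}\label{cor:main}
Under (S), $K$ is an ellipsoid if $H_u\neq H_{-u}$ for a dense set of directions $u$, or if $\delta$ is not linear on any non-empty open set.
\end{cor}

For $d\geq 4$, these statements contain the results on symmetric sections quoted in the Introduction (for a common point, when it is interior to $K$), as well as the conjecture of Barker and Larman.

\subsection{Spherical symmetry of the slices}

We shall use the criterion of \citet{eaton} in the form given by \citet[Lemma 2.1]{ABH}.

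\begin{lemma}\label{lem:eaton}
An integrable random vector $Y$ in $\RR^k$, $k\ge2$, is spherically symmetric if and only if $\Ex[w'^\top Y\,\mathds 1_{w^\top Y\ge a}]=0$ for all orthonormal pairs $w,w'$ and all $a\in\RR$.
\end{lemma}

We call $u$ \emph{regular} if $K$ has a unique supporting hyperplane at almost every point of $\partial C_u$, with respect to the $(d-2)$-dimensional Hausdorff measure $\sigma$.

\begin{lemma}\label{lem:reg}
The directions which are not regular lie on countably many great circles.
\end{lemma}

As $\Sp$ has dimension at least three, it follows that the regular directions are dense. Moreover, any two of them in a connected open set can be joined within that set by a path of regular directions.

A symmetric section is \emph{diametral} if each of its chords through its centre is a longest chord of $K$ in that direction. Recall that a chord is longest if and only if $K$ has opposite outer normals at its endpoints. We call $u$ diametral if $C_u$ is. These directions form a closed set.

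A \emph{body of revolution} in a $k$-dimensional flat is a convex body which in suitable affine coordinates has the form
\[
\{(\xi,y)\in\RR^{k-1}\times J\mid \|\xi\|^2\le\rho(y)\}
\]
for an interval $J$. We call $\rho$ its profile, $\{\xi=0\}$ its axis, the direction space of $\{y=0\}$ its equatorial subspace, and its intersections with $\{y=s\}$ its slices. A full-dimensional limit of such bodies is again of this type. In isotropic position all affine symmetries of a body are orthogonal, and for $k\ge3$ the rotations about two different axes generate a group which is transitive on the sphere. Hence, for $k\ge3$, the axis and the equatorial subspace of a body of revolution other than an ellipsoid are unique, and they depend continuously on the body.

\begin{prop}\label{prop:rev}
If $u$ is regular and not diametral, then $C_u$ is a body of revolution.
\end{prop}

\subsection{The local form of the exceptional solutions}

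If the section in Proposition \ref{prop:rev} is not an ellipsoid, the neighbouring hyperplanes are determined explicitly.

\begin{prop}\label{prop:local}
Let $u_0$ be regular and not diametral, and suppose that $C_{u_0}$ is not an ellipsoid. Then there are a non-constant affine function $y$ and a quadratic polynomial $Q$ on $\RR^d$ with the following properties. The gradient $\nabla Q$ maps $\Pi_0=\{y=0\}$ bijectively onto a hyperplane not containing the origin, and for all $u$ near $u_0$:
\begin{enumerate}
\item[(i)] $c(u)\in\Pi_0$, and $\nabla Q(c(u))$ is a multiple of $u$;
\item[(ii)] $y$ is not constant on $H_u$, the polynomial $Q$ is strictly convex on each flat $H_u\cap\{y=s\}$, and $C_u\cap\{y=s\}$ is a (possibly empty) sublevel set of $Q$ in that flat.
\end{enumerate}
\end{prop}

\section{Extension to the whole family of hyperplanes}\label{sec:global}

\subsection{Excluding the exceptional solutions}

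The families in Proposition \ref{prop:local} do exist, see Section \ref{sec:ex}. However, they cannot be continued to all directions. Such a family must run through full rings of directions until its sections become small ellipsoids. Beyond that point, the hyperplanes are trapped between two spheres on $\partial K$.

\begin{prop}\label{prop:noexc}
If $u$ is regular and not diametral, then $C_u$ is an ellipsoid.
\end{prop}

\subsection{From ellipsoidal sections to the body}

Let $\mathcal Z$ be the closure of the set of regular diametral directions, and let $\Omega=\Sp\setminus\mathcal Z$. All directions in $\mathcal Z$ are diametral. By Proposition \ref{prop:noexc} and continuity, $C_u$ is an ellipsoid for every $u\in\Omega$.

\begin{prop}\label{prop:central}
For each $u\in\Omega$ there is an ellipsoid whose boundary coincides with $\partial K$ in a neighbourhood of its central section orthogonal to $u$.
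\end{prop}

Thus $K$ has a diametral section orthogonal to every direction, from which its symmetry follows. Part (c) of Theorem \ref{th:main} then comes from the Blaschke--Kakutani theorem, see \citet{kakutani} and \citet[Chapter 12]{gruber}. This theorem states that a body $K=-K$ in dimension at least three is an ellipsoid if for every $u$ some linear projection onto $u^\perp$ maps $K$ into itself.

\section{Examples}\label{sec:ex}

The conclusion of Theorem \ref{th:main}(c) cannot be replaced by the statement that $\delta$ is linear. As in \citet{MM}, let $K$ be a ball centred at the origin with two small opposite caps removed. Take $\delta=0$, except for a small bump near the axis of the caps. Then (S) holds, and the non-central sections are balls. The other alternative in (b) occurs for a cylinder over any symmetric base, with the same $\delta$.

Next, we show that an open set of directions does not suffice. Write points as $(\zeta,y)\in\RR^{d-1}\times\RR$, and let
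\[
K=\{\|\zeta\|^2-2y\le E(y)\},\qquad E(y)=1-y^2-y^4 .
\]
This convex body is not centrally symmetric. For $z\in\RR^{d-1}$ with $r=\|z\|>0$, the points of the hyperplane $\{z^\top\zeta-y=r^2\}$ can be written as $\zeta=z+\xi+yz/r^2$ with $\xi\perp z$, and then
\begin{equation}\label{eq:ring}
\|\zeta\|^2-2y=\|\xi\|^2+r^2+y^2/r^2 .
\end{equation}
Since $E$ is even, for $0<r<1$ the section is symmetric about $(z,0)$, and it is not an ellipsoid. The normals of these hyperplanes fill an open subset of $\Sp$.

\section{Appendix: Proofs}

\subsection{Proofs for Section \ref{sec:local}}

Theorem \ref{th:main} is proved at the end of Section \ref{sec:proofs3}.

\begin{proof}[Proof of Lemma \ref{lem:reg}]
The restriction $\mu$ of $\sigma$ to the set of points of $\partial K$ with more than one supporting hyperplane is $\sigma$-finite \citep[Theorem 2.2.5]{schneider}. Distinct $(d-2)$-flats meet in a $\mu$-null set, so only countably many of them, $F_1,F_2,\ldots$, have positive measure. Two distinct hyperplanes containing no $F_j$ also meet in a null set, so only countably many such hyperplanes have positive measure. The normals of the hyperplanes through a given $F_j$ form a great circle.
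\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rev}]
The notation and the first two steps, which apply to any regular $u_0$, will be used again below. Choose affine coordinates $(\xi,t)\in\RR^{d-1}\times\RR$ such that $H_{u_0}=\{t=0\}$ and $c(u_0)=0$, and such that a uniform vector $Y$ on $C=C_{u_0}$ has a scalar covariance matrix. Nearby hyperplanes are graphs of affine functions $\ell(\xi)=s+w^\top\xi$, and we write $\ell=(s,w)$. Let $C^\ell=\{\xi\mid(\xi,\ell(\xi))\in K\}$, with centroid $m(\ell)$. The hyperplanes $H_u$ with $u$ near $u_0$ form a topological manifold $\mathcal M$ of dimension $d-1$ in the $d$-dimensional space of all $\ell$.

\emph{Step 1: Differentiation.} We call $F$ strictly differentiable at $0$ if $F(\ell)-F(\ell')=DF(\ell-\ell')+o(\|\ell-\ell'\|)$ as $\ell,\ell'\to0$. For almost every $\xi\in\partial C$ let $(v,\lambda)$, $\|v\|=1$, be the outer normal of $K$ at $(\xi,0)$.

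The radial function of $C^\ell$ is Lipschitz in $\ell$, uniformly in the direction. The gauge of $K$ is convex, so it is strictly differentiable wherever it is differentiable. Hence the radial function is strictly differentiable at $\ell=0$ in almost every direction, and the boundary moves with normal velocity $-\lambda\ell$. By dominated convergence, for continuous $\phi$ the integral $\int_{C^\ell}\phi$ is strictly differentiable at $0$, with derivative $\ell\mapsto-\int_{\partial C}\phi\lambda\ell\dd\sigma$. In particular, $m$ has the strict derivative
\begin{equation}\label{eq:A}
A\ell=-\frac1{|C|}\int_{\partial C}\xi\,\lambda\,\ell\dd\sigma .
\end{equation}

A \emph{secant limit} of a set $\mathcal M'\subset\mathcal M$ is a limit of vectors $(\ell_k-\ell_k')/\|\ell_k-\ell_k'\|$, where $\ell_k\ne\ell_k'$ lie in $\mathcal M'$ and tend to $0$. If $\mathcal M'$ is open in $\mathcal M$ and has $0$ in its closure, then
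\begin{equation}\label{eq:span}
\text{the secant limits of $\mathcal M'$ span a space of dimension at least $d-1$.}
\end{equation}
Indeed, the orthogonal projection onto this span is injective on $\mathcal M'$ near $0$, and invariance of domain applies.

For odd $\phi\in C^1$, the integral $\int_{C^\ell}\phi(\xi-m(\ell))\dd\xi$ vanishes on $\mathcal M$. By the divergence theorem its strict derivative is $-\int_{\partial C}\phi\,(\lambda\ell+v^\top A\ell)\dd\sigma$. Let $\lambda_e$ and $\lambda_o$ be the even and odd parts of $\lambda$. Then all secant limits of $\mathcal M$ belong to the linear space
\[
T=\{\ell=(s,w)\mid \lambda_e\,w^\top\xi+\lambda_o\,s+v^\top A\ell=0\ \text{ a.e.\ on }\partial C\}.
\]
Thus $\dim T\ge d-1$, and $W=\{w\mid(0,w)\in T\}$ has dimension at least $d-2\ge2$. This is where we need $d\geq4$.

\emph{Step 2: Tangent linear fields.} Write $Aw=A(0,w)$. For linearly independent $w,w'\in W$, put $M=(Aw)w'^\top-(Aw')w^\top$. Eliminating $\lambda_e$ gives $v^\top M\xi=0$ almost everywhere, so that
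\begin{equation}\label{eq:div}
\int_C\operatorname{div}(\phi\,M\xi)\dd\xi=0\qquad\text{for all Lipschitz }\phi .
\end{equation}
The choice $\phi=1$ gives $\operatorname{tr}M=0$, and then $\phi=(e^\top\xi)^2$ gives $e^\top Me=0$. That is, $(e^\top Aw)(e^\top w')=(e^\top Aw')(e^\top w)$ for all $e$. Comparing linear factors, we find a number $\theta$ with
\begin{equation}\label{eq:theta}
Aw=\theta w\qquad\text{for all } w\in W .
\end{equation}
If $\theta=0$, then $\lambda_e=0$ almost everywhere. The normals of $K$ at $\pm\xi$ are then opposite, and $u_0$ is diametral. Conversely, if $u_0$ is diametral, then $\lambda_e=0$ almost everywhere, and \eqref{eq:A} gives
\begin{equation}\label{eq:diam}
A(0,w)=0\qquad\text{for all } w\in\RR^{d-1}.
\end{equation}

\emph{Step 3: The moment equations.} Let $u_0$ be non-diametral, so that $\theta\ne0$. For orthonormal $w,w'\in W$ we have $M=\theta(ww'^\top-w'w^\top)$. Let $\xi^\perp$ denote the component of $\xi$ orthogonal to $W$. Apply \eqref{eq:div} to $\phi=(w^\top\xi-a)_+\,\psi(\xi^\perp)$, where $\psi\ge0$ is Lipschitz. This yields
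\[
\Ex\big[w'^\top Y\,\mathds 1_{w^\top Y\ge a}\,\psi(Y^\perp)\big]=0 .
\]
By Lemma \ref{lem:eaton}, the $W$-component of $Y$ is spherically symmetric under each weight $\psi(Y^\perp)$. Hence $C$ is invariant under the orthogonal group of $W$. It is a ball if $\dim W=d-1$, and otherwise it is a body of revolution with equatorial subspace $W$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $H_1,H_2,H_3$ be hyperplanes with linearly independent normals, and let $Q_i$ be a polynomial of degree at most two on $H_i$. Suppose that any two of the $Q_i$ are positive multiples of each other on the intersection of their domains, and that they do not vanish identically on $H_1\cap H_2\cap H_3$. Then there is a polynomial $Q$ of degree at most two whose restriction to each $H_i$ is a positive multiple of $Q_i$. If any three of the pairs $(H_i,Q_i)$, $i=1,\ldots,4$, satisfy the hypothesis, then $Q|_{H_4}$ is also a positive multiple of $Q_4$.
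\end{lemma}

\begin{proof}
Let $H_i=\{l_i=0\}$ with $l_i$ affine. After scaling, $Q_1$ and $Q_2$ agree on $H_1\cap H_2$ and have a common quadratic extension $Q'$. Scale $Q_3$ so that it agrees with $Q'$ on the triple intersection. It then agrees with $Q'$ on $H_3\cap H_1$ and on $H_3\cap H_2$. Hence $Q_3$ is the restriction of $Q=Q'+\kappa l_1l_2$ for some $\kappa$.

In the same way, after scaling, $Q_4=Q+\kappa' l_1l_2$ on $H_4$. On $H_3\cap H_4$ we have $Q_4=\alpha Q$, and restriction to $H_1\cap H_3\cap H_4$ shows that $\alpha=1$. Since $l_1l_2$ does not vanish identically on $H_3\cap H_4$, we get $\kappa'=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We keep the above notation. Since $C$ is not an ellipsoid, $\dim W=d-2$ and $\dim T=d-1$. By Proposition \ref{prop:rev} and density, for all $u$ near $u_0$ the section $C_u$ is a body of revolution which is not an ellipsoid. Let $W_u$ be its equatorial subspace. The orthogonal projection $\mathcal M\to T$ is injective near $0$, and hence open. So for every small $\tau\in T$ there is a member $\tau+o(\|\tau\|)$ of $\mathcal M$.

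\emph{Step 1: Crossing pairs.} Say that $H_u$ and $H_{u'}$ \emph{cross} if the corresponding $\ell,\ell'$ are small and the direction of $\ell-\ell'$ is close to that of a vector $(0,w)$, $w\in W$. Then $F=H_u\cap H_{u'}$ is close to a flat containing the axis of $C$. Hence $K\cap F$ is close to the meridian section $C\cap w^\perp$, which is not an ellipsoid.

As a section of $C_u$, the set $K\cap F$ is a body of revolution with the $(d-3)$-dimensional equatorial subspace $W_u\cap u'^\perp$. The same holds with $u$ and $u'$ interchanged. We claim that, if the closeness is sufficient,
\begin{equation}\label{eq:cross}
W_u\cap u'^\perp=W_{u'}\cap u^\perp .
\end{equation}
Both spaces are close to $W\cap w^\perp$. If they were different, then in isotropic position $K\cap F$ would have two distinct axes enclosing a small angle. For $d\ge5$ it would be a ball. For $d=4$ it would be invariant under a rotation by a small non-zero angle, and hence close to a disc. Both cases are impossible.

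\emph{Step 2: A common direction for the slices.} Let $(-b,b)$ be the open range of the axial coordinate on $C$, and let $\rho$ be the profile of $C$. Fix a compact interval $I\subset(-b,b)$ symmetric about $0$. If $\rho$ is not a polynomial of degree at most two on $(-b,b)$, we take $I$ so large that the same is true on the interior of $I$.

Choose $w_1,w_2,w_3\in W$ such that no three of $0,w_1,w_2,w_3$ are collinear. Let $u_1,u_2,u_3$ correspond to members $\varepsilon(0,w_i)+o(\varepsilon)$ of $\mathcal M$. Take $\varepsilon$ small, and then a sufficiently small neighbourhood $N$ of $u_0$. For $u\in N$, any two of $H_u,H_{u_1},H_{u_2},H_{u_3}$ cross. Any three of them meet in a $(d-3)$-flat which is close to a flat containing the axis of $C$.

By \eqref{eq:cross}, $\Pi=W_{u_1}+W_{u_2}$ is a hyperplane. For $u\in N\cup\{u_3\}$, the subspaces $W_u\cap u_1^\perp$ and $W_u\cap u_2^\perp$ lie in $\Pi$. They are distinct, since the direction space of $H_u\cap H_{u_1}\cap H_{u_2}$ is not contained in $W_u$. Hence $W_u\subset\Pi$.

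Since $W_{u_1}\not\subset u_0^\perp$, we have $\Pi\neq u_0^\perp$. Let $y$ be the affine function which is constant along $\Pi$ and equals the axial coordinate on $H_{u_0}$. On $H_{u_i}$ it is constant along $W_{u_i}$ and agrees with the axial coordinate of $C$ on $H_{u_i}\cap H_{u_0}$. So it is an axial coordinate for $C_{u_i}$, close to that of $C$. In particular, all the above double and triple intersections meet the interior of $K$ at every height $y\in I$.

\emph{Step 3: Construction of $Q$.} For $u\in N\cup\{u_1,u_2,u_3\}$, the section $C_u$ is given on its range of heights by $B_u\le\rho_u(y)$. Here $B_u$ is a non-negative quadratic polynomial on $H_u$ which vanishes exactly on the axis. Fix three heights in $I$, and let $\pi_u$ be the polynomial of degree at most two which interpolates $\rho_u$ at them. Put
\[
Q_u=B_u-\pi_u(y),\qquad E_u=\rho_u-\pi_u .
\]
Consider one of our crossing pairs, with intersection $F$. For $s\in I$, the inequalities $Q_u\le E_u(s)$ and $Q_{u'}\le E_{u'}(s)$ define the same non-degenerate ellipsoid in $F\cap\{y=s\}$. Thus
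\[
Q_u-\kappa Q_{u'}=E_u(y)-\kappa E_{u'}(y)\qquad\text{on }F\cap\{y\in I\},
\]
where $\kappa>0$ is determined by the leading terms and does not depend on $s$. This expression is a polynomial of degree at most two in $y$ with three zeros, so it vanishes.

Each $Q_u$ is negative at some point of each of its triple intersections, so Lemma \ref{lem:glue} applies. After rescaling, $Q_u=Q|_{H_u}$ for a single polynomial $Q$, and $E_u=E$ on $I$ for a single function $E$. This proves (ii).

\emph{Step 4: The centres.} The profile $\rho_u$ is even about $\eta(u)=y(c(u))$, and $\eta(u_0)=0$. We claim that $\eta=0$ near $u_0$.

Suppose first that $\rho$ is not quadratic on the interior of $I$. As $\rho_u=E+\pi_u$ there, the distribution $E''$ is even both about $0$ and about $\eta(u)$. If $\eta$ took arbitrarily small non-zero values, $E''$ would be invariant under arbitrarily small translations. It would then be constant, a contradiction.

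Otherwise $\rho$ is quadratic on $(-b,b)$. Since $C$ is not an ellipsoid, $\rho(\pm b)>0$, so $C$ ends in two flat faces. A crossing hyperplane passes through the relative interiors of these faces. The intersection therefore ends abruptly at the heights $\pm b$, and so does the other section, since its profile is continuous on its range. Passing from $u_0$ to $u_1$ and then to $u\in N$, we see that $C_u$ has the range $[-b,b]$. Again $\eta(u)=0$.

Add a multiple of $y$ to $Q$ so that $\pi_{u_0}$ becomes even. Then $E$ is even on $I$, and so is $\pi_u$ for all $u$ near $u_0$. Hence $Q|_{H_u}$ is even about $c(u)$, which proves (i).

Finally, suppose that $\nabla Q(c(u))=0$ for all $u$ near $u_0$. Along the members $\varepsilon(0,w)+o(\varepsilon)$ of $\mathcal M$, $w\in W$, the centre moves with velocity $\theta w\ne0$ by \eqref{eq:theta}. So the Hessian of $Q$ annihilates $W$, contrary to (ii). Therefore the affine subspace $\nabla Q(\Pi_0)$, of dimension at most $d-1$, contains non-zero multiples of all $u$ in some open set. It must be a hyperplane which misses the origin.
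\end{proof}

\subsection{Proofs for Section \ref{sec:global}}\label{sec:proofs3}

\begin{proof}[Proof of Proposition \ref{prop:noexc}]
Suppose that $u_0$ is a counterexample, and take $y$, $Q$, $\Pi_0$ from Proposition \ref{prop:local}. Let $\Pi$ be the direction space of $\Pi_0$, and let $Q''$ be the Hessian of $Q$. For $z\in\Pi_0$ let $H(z)$ be the hyperplane through $z$ orthogonal to $\nabla Q(z)$. Put
\[
u(z)=\pm\nabla Q(z)/\|\nabla Q(z)\|,
\]
with the sign fixed by $u(c(u_0))=u_0$. This is a diffeomorphism of $\Pi_0$ onto an open hemisphere. The points $z$ for which $u(z)$ is not regular lie on countably many lines.

Write $C(z)=C_{u(z)}$. Let $D$ be the interior of the set of those $z$ for which $H_{u(z)}=H(z)$, $c(u(z))=z$, property (ii) holds for $u(z)$, and $C(z)$ is not an ellipsoid. Then $D$ is non-empty and contained in $K$.

\emph{Step 1: If $z\in\overline D$, $u(z)$ is regular and $C(z)$ is not an ellipsoid, then $z\in D$.}

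Take a non-zero $e\in\Pi\cap u(z)^\perp$, and pairs of points $z_k,\ z_k+\varepsilon_ke$ in $D$ which tend to $z$. Use the coordinates of the proof of Proposition \ref{prop:rev} at $u(z)$. The difference quotients of the corresponding hyperplanes converge to the derivative of $H(\cdot)$ at $z$ in the direction $e$. This derivative has the form $(0,w)$, because $z'\in H(z')$ for all $z'$ and $e$ is parallel to $H(z)$. By strict differentiability, $A(0,w)=e\ne0$. In view of \eqref{eq:diam}, $u(z)$ is not diametral.

Proposition \ref{prop:local} now provides $y_*$ and $Q_*$ at $u(z)$. On the part of $D$ near $z$, which is open and non-empty, we have $y_*=0$, and $\nabla Q_*$ is parallel to $\nabla Q$. Hence $y_*$ is a multiple of $y$. Two linear isomorphisms which are pointwise parallel on an open set are proportional. Applying this to the homogenized gradients gives $\nabla Q_*=\mu\nabla Q$ on $\Pi_0$, so that $Q_*=\mu Q+\alpha y^2+\beta$, where $\mu>0$ by (ii). Thus (i) and (ii) hold near $u(z)$ for $y$ and $Q$, and $z\in D$.

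\emph{Step 2: The level sets of $Q$.} For $z\in D$ let $\rho_z(s)$ be the oscillation of $Q$ on $C(z)\cap\{y=s\}$, with value $0$ if this slice is empty. This is a profile of $C(z)$, and it is upper semicontinuous in $z$.

Let $z'\in D$ be close to $z$ with $Q(z')=Q(z)$, and put $e=z'-z$. Then $e$ lies within $O(\|e\|^2)$ of $\Pi\cap u(z)^\perp$, so $e^\top Q''e>0$. The affine reflection
\[
x\longmapsto x-2\,\frac{e^\top\nabla Q(x)}{e^\top Q''e}\,e
\]
preserves $Q$ and $y$, and it maps $z$ to $z'$ and $H(z)$ to $H(z')$. Its mirror meets $H(z)$ in the flat $\{e^\top Q''(x-z)=\frac12e^\top Q''e\}$. This flat lies in $H(z')$ as well, and at each height it passes within $O(\|e\|)$ of the axis of $C(z)$. If $\rho_z(s)>0$, the flat therefore cuts the slice at height $s$ in a non-degenerate ellipsoid. That ellipsoid determines the slice of $C(z')$, and we obtain $\rho_{z'}(s)=\rho_z(s)$ for $z'$ near $z$. Together with semicontinuity, this shows that $\rho_z$ does not change along a path in $D$ on which $Q$ is constant.

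Consider a path in a level set of $Q|_{\Pi_0}$ which starts in $D$ and along which $u(\cdot)$ is regular. It cannot leave $D$. At a first exit point the section would be a limit of affine copies of one non-ellipsoidal body, and Step 1 would apply.

Now fix $z\in D$, and let $\Lambda$ be the component of $z$ in the non-singular part of its level set. Any smooth arc in $\Lambda$ can be embedded in a tube consisting of a $(d-2)$-parameter family of arcs, each lying in a level set. As $d-2\ge2$, almost all of these arcs avoid the countably many exceptional lines. Hence $\Lambda\subset\overline D\subset K$, and the sections along $\Lambda$ all have the form (ii) with the profile $\rho_z$. In particular, $\Lambda$ is bounded. Since $Q''$ is positive definite on a hyperplane of $\Pi$, this forces $Q''$ to be positive definite on $\Pi$.

\emph{Step 3: The last ring.} We complete the square, rescale $y$, and drop terms $\alpha y^2+\beta$ from $Q$. This gives affine coordinates $(\zeta,y)\in\RR^{d-1}\times\RR$ in which $Q=\|\zeta\|^2-2y$. The term in $y$ is present because $\nabla Q\neq0$ on $\Pi_0$. Replacing $\delta(u)$ by $-\delta(-u)$ if necessary, we have, with $r=\|z\|$,
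\[
u(z)=\frac{(z,-1)}{\sqrt{1+r^2}},\qquad H(z)=\{z^\top\zeta-y=r^2\},
\]
and \eqref{eq:ring} holds on $H(z)$.

Let $R=\sup_{z\in D}\|z\|$, and choose radii $r_k\uparrow R$ of points of $D$. By Step 2, the hyperplanes $H(z)$ with $\|z\|=r_k$ belong to our family, and their sections are rotated copies of each other. The same then holds for $\|z\|=R$. This last ring contains regular points and does not meet $D$. By Step 1, its sections are ellipsoids.

Let $[-b,b]$ be the range of $y$ on these ellipsoids. Rotating them, we see that in the zone $|y|<b$ the boundary $\partial K$ coincides with a quadric
\[
\mathcal Q=\{\|\zeta\|^2-2y=P(y)\},
\]
where $P$ is an even polynomial of degree at most two with $P(b)=R^2+b^2/R^2$. For any $z\neq0$, the ellipsoid cut out of $\mathcal Q$ by $H(z)$ is given by
\begin{equation}\label{eq:prof}
\|\xi\|^2=P(y)-r^2-y^2/r^2 .
\end{equation}
If this ellipsoid is non-degenerate and $r^2+b^2/r^2\ge P(b)$, then it lies in $\{|y|\le b\}$, and $C(z)$ is an ellipsoid. Therefore $r_k^2+b^2/r_k^2<R^2+b^2/R^2$ for large $k$, which implies that $R^2>b$. The slices of $K$ at the heights $\pm b$ are thus balls of positive radii $R\pm b/R$, centred on the axis $\zeta=0$. We denote them by $\Gamma_\pm$.

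We claim that
\begin{equation}\label{eq:stop}
\begin{gathered}
\text{for no $\varepsilon>0$ does $\partial K$ meet $\mathcal Q$ at all heights in $(b,b+\varepsilon)$,}\\
\text{and the same holds for $(-b-\varepsilon,-b)$.}
\end{gathered}
\end{equation}
Suppose that it does in $(b,b+\varepsilon)$; the other case is analogous. For large $k$ and $\|z\|=r_k$, the range of $y$ on $C(z)$ is $[-b_k,b_k]$ with $b\le b_k<b+\varepsilon$. By rotation, the slices of $K$ with $|y|<b_k$ are balls centred on the axis. So the profile of $C(z)$ is given by \eqref{eq:prof} for $0\le y<b_k$, and by evenness on the whole range. Since $C(z)$ is not an ellipsoid, the profile is positive at $b_k$. The midpoint of the top face of $C(z)$ then lies in the relative interior of the slice of $K$ at height $b_k$. As $K$ has points at greater heights, this midpoint is an interior point of $K$. But it belongs to $\partial C(z)\subset\partial K$. This proves \eqref{eq:stop}.

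\emph{Step 4: The hyperplanes are trapped.} For $u=(U,u_y)$ we have $h_{\Gamma_\pm}(u)=(R\pm b/R)\|U\|\pm bu_y$. Hence
\[
\mathcal C=\{u\in\Sp\mid h_{\Gamma_+}(u)\ge h_{\Gamma_-}(u)\}=\{u\in\Sp\mid u_y\ge-\|U\|/R\}
\]
is a spherical cap, and $u(z)\in\mathcal C$ if and only if $\|z\|\ge R$. Let $\mathcal C'$ be $\mathcal C$ with its pole $(0,1)$ removed, and put
\[
\mathcal A=\{u\in\mathcal C'\mid \delta(u)\ge h_{\Gamma_+}(u),\ C_u\subset\{|y|\le b\}\}.
\]
This set is closed in $\mathcal C'$ and contains $u(z)$ for $\|z\|=R$. We show that it is open in $\mathcal C'$.

Let $u'\in\mathcal A$. The hyperplane $H_{u'}$ meets each of $\Gamma_\pm$ in at most one point, so $\partial C_{u'}=\mathcal Q\cap H_{u'}$ is the boundary of an ellipsoid. For $u\in\mathcal C'$ near $u'$, the set $\mathcal E_u=\mathcal Q\cap H_u$ also bounds an ellipsoid, and it coincides with $\partial C_u$ in the zone $|y|<b$. Moreover, $\eta=y(c(u))$ satisfies $|\eta|<b$, and the centres of $\Gamma_\pm$ lie in $\{u^\top x<\delta(u)\}$. The reflection in $c(u)$ maps an open part of $\mathcal E_u$ into $\mathcal E_u$, so $c(u)$ is the centre of $\mathcal E_u$. It suffices to show that $\mathcal E_u\subset\{|y|\le b\}$, for then $\partial C_u=\mathcal E_u$ and $H_u$ does not pass through the relative interior of $\Gamma_\pm$.

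Suppose that $\eta>0$ and that $\mathcal E_u$ leaves $\{|y|\le b\}$. Then it has points at all heights slightly above $b$. Their reflections in $c(u)$ lie in the zone $|y|<b$, and hence on $\partial C_u$. By the symmetry of $C_u$, the points themselves lie on $\partial C_u$, contrary to \eqref{eq:stop}. The case $\eta<0$ is analogous.

If $\eta=0$, write $c(u)=(z,0)$. As $P$ is even and $c(u)$ is the centre of $\mathcal E_u$, we have $H_u=H(z)$ and $u=\pm u(z)$. The origin lies between the centres of $\Gamma_\pm$, so $\delta(u)>0$ and the sign is positive. Since $u\in\mathcal C$, we get $r\ge R>\sqrt b$, and so $r^2+b^2/r^2\ge P(b)$. By \eqref{eq:prof}, $\mathcal E_u\subset\{|y|\le b\}$.

As $\mathcal C'$ is connected, $\mathcal A=\mathcal C'$, and therefore $\delta\ge h_{\Gamma_+}$ on $\mathcal C$. Now let $n$ be an outer unit normal of $K$ at a relative boundary point of $\Gamma_+$. Then $h_{\Gamma_+}(n)=h_K(n)\ge h_{\Gamma_-}(n)$, so $n\in\mathcal C$ and $\delta(n)\ge h_K(n)$. Thus $H_n$ misses the interior of $K$, which contradicts (S).
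\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:central}]
Let $\Omega_0$ be a component of $\Omega$, and write $\phi_x(u)=\delta(u)-x^\top u$.

\emph{Step 1: A common quadric.} Let $u_0\in\Omega_0$. Suppose first that $\phi_x$ has a local extremum at $u_0$ for every $x$ in the relative interior of $C_{u_0}$. These extrema are all of the same type, say minima, since $\phi_x-\phi_{x'}$ changes sign near $u_0$ when $x\ne x'$. Using the vertices of a small simplex around $c(u_0)$, we get $\phi_{c(u_0)}(u)\ge\varepsilon\|u-u_0\|$ near $u_0$. Then $u_0$ is a strict local extremum of $\phi_x$ for some $x\in\mathbb Q^d$. There are only countably many such points $u_0$.

For any other $u_0$, there is an interior point $x$ of $K$ on $H_{u_0}$ such that $\phi_x$ takes both signs in every ball around $u_0$. Its zero set separates the ball, so it is not contained in finitely many great circles. We can therefore choose $u_1,u_2,u_3\in\Omega_0$ with $x\in H_{u_i}$, such that any three of $u_0,\ldots,u_3$ are linearly independent. For $u$ near $u_0$, any three of $H_u,H_{u_1},H_{u_2},H_{u_3}$ then meet in the interior of $K$. By Lemma \ref{lem:glue}, there is a quadratic polynomial $Q$ with
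\begin{equation}\label{eq:quadric}
C_u=H_u\cap\{Q\le0\}
\end{equation}
for all $u$ near $u_0$.

For $u$ in a connected open set, the union of the $\partial C_u$ contains an open piece of $\partial K$. Indeed, by the intermediate value theorem it contains all $x\in\partial K$ for which $\phi_x$ has opposite signs at two given directions. So the local polynomials $Q$ are proportional wherever their neighbourhoods overlap. A countable set does not disconnect $\Omega_0$, and hence \eqref{eq:quadric} holds on $\overline{\Omega_0}$ with a single $Q$.

If $\Omega_0=\Sp$, every $p\in\partial K$ lies on some $H_u$, because $\phi_p$ has opposite signs at $\pm n$ for an outer normal $n$ at $p$. Then $K$ is an ellipsoid, and we are done. Assume from now on that $\partial\Omega_0\ne\emptyset$.

\emph{Step 2: The quadric is an ellipsoid.} We claim that a regular $u\in\overline{\Omega_0}$ is diametral if and only if $\nabla Q(c(u))=0$. In the coordinates of the proof of Proposition \ref{prop:rev} at $u$, after scaling,
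\[
Q=\|\xi\|^2+2t(\beta^\top\xi+\gamma)+\alpha t^2-a,\qquad a>0 .
\]
The centre of the section of $\{Q\le0\}$ by $\ell=(s,w)$ is a smooth function of $\ell$, with derivative $-(s\beta+\gamma w)$ at $0$. This derivative agrees with $A$ on the span of the secant limits of the hyperplanes from $\Omega_0$. By \eqref{eq:span}, the span contains a vector $(0,w)\neq0$, and $w\in W$. Now \eqref{eq:theta} gives $\theta=-\gamma$, and the claim follows.

Since $\partial\Omega_0\subset\mathcal Z$, every ball around a point of $\partial\Omega_0$ contains regular directions both in $\Omega_0$ and in $\mathcal Z$. Joining them by a path of regular directions, we see that regular directions are dense in $\partial\Omega_0$. Hence $\nabla Q(c(u))=0$ on $\partial\Omega_0$.

Taking one of these centres as the origin, we may write $Q=x^\top Bx-1$, where $B$ is positive definite on a hyperplane. If $B$ were singular, all centres $c(u)$, $u\in\Omega_0$, would lie in its kernel. The regular directions in $\Omega_0$ would then be diametral, which they are not. If $B$ were indefinite, $\{Q=0\}$ would be a hyperboloid of one sheet, no open piece of which lies on a convex surface. So $\mathcal E=\{Q\le0\}$ is an ellipsoid centred at the origin, and $\delta=0$ on $\partial\Omega_0$.

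\emph{Step 3: Central sections.} Let $x\in\partial\mathcal E$ be orthogonal to some $u_0\in\Omega_0$. We show that $\phi_x$ has a zero in $\Omega_0$. By \eqref{eq:quadric}, this implies that $x\in\partial K$.

Suppose that $\phi_x(u_0)>0$. The open hemisphere $\{x^\top u>0\}$ meets $\Omega_0$. If it is contained in $\Omega_0$, then $\phi_x<0$ at the outer normal of $\mathcal E$ at $x$, by \eqref{eq:quadric}. If not, it contains a point of $\partial\Omega_0$, where $\phi_x=-x^\top u<0$. In both cases $\phi_x$ changes sign on the connected set $\Omega_0$. If $\phi_x(u_0)<0$, we use the opposite hemisphere.

The points $x\in\partial\mathcal E$ for which $x^\perp$ meets $\Omega_0$ form an open subset of $\partial\mathcal E$. It contains $\partial\mathcal E\cap u^\perp$ for every $u\in\Omega_0$, and we have shown that it lies in $\partial K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
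For every $u$ there is a diametral section $C_u'$ orthogonal to $u$. For $u\in\mathcal Z$ we take $C_u$, and for $u\in\Omega$ we take the central section from Proposition \ref{prop:central}.

(a) For almost every $n$, the supporting hyperplanes of $K$ with normals $\pm n$ touch $K$ in single points $p$ and $p'$. Then $[p,p']$ is the only longest chord in its direction. Hence $C_u'$ has the centre $(p+p')/2$ for every $u\perp p-p'$. Any two such chords have a common orthogonal direction, so they all have the same midpoint $O$. Thus $h_K(n)-h_K(-n)=2n^\top O$ for almost every $n$, and $K$ is symmetric about $O$. We take $O=0$.

(b) For $u\in\Omega$ the section $C_u$ is an ellipsoid. Let $u\in\mathcal Z$ with $0\notin H_u$, and put $c=c(u)$. The chords through $0$ are longest chords, so $C_u-c=K\cap u^\perp$. By symmetry and convexity, $K\supset(K\cap u^\perp)+[-c,c]$. Each point of $\partial K\cap u^\perp$ is then the midpoint of a segment in $K$ parallel to $c$, so all its supporting hyperplanes are parallel to $c$. Hence $K\subset(K\cap u^\perp)+\RR c$. This proves (b), and it shows that the projection onto $u^\perp$ along $c$ maps $K$ into itself.

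(c) Let $u\in\Omega$. The central chords of $C_u'$ are the unique longest chords in their directions, because $K$ is strictly convex near their endpoints. So $C_u'=K\cap u^\perp$. Along this section $K$ has the supporting hyperplanes of an ellipsoid, and these are parallel to a common direction. Again a projection onto $u^\perp$ maps $K$ into itself.

Let $\mathcal P$ be the set of all $u$ for which such a projection exists. It is closed and symmetric, and we have shown that it contains every $u$ with $0\notin H_u$. If $K$ is not an ellipsoid, then $\mathcal P\ne\Sp$ by the Blaschke--Kakutani theorem. The complement of $\mathcal P$ is then a non-empty, open, symmetric set on which $0\in H_u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Aitchison et al.(1971)]{APR}
Aitchison, P.~W., Petty, C.~M. and Rogers, C.~A. (1971). A convex body with a false centre is an ellipsoid. \emph{Mathematika} \textbf{18} 50--59.

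\bibitem[Albisetti et al.(2020)]{ABH}
Albisetti, I., Balabdaoui, F. and Holzmann, H. (2020). Testing for spherical and elliptical symmetry. \emph{J. Multivariate Anal.} \textbf{180} 104667.

\bibitem[Alfonseca and Zawalski(2025)]{AZ}
Alfonseca, M.~A. and Zawalski, B. (2025). On Bezdek's conjecture for high-dimensional convex bodies with an aligned center of symmetry. arXiv:2501.06337.

\bibitem[Barker and Larman(2001)]{BL}
Barker, J.~A. and Larman, D.~G. (2001). Determination of convex bodies by certain sets of sectional volumes. \emph{Discrete Math.} \textbf{241} 79--96.

\bibitem[Bianchi and Gruber(1987)]{BG}
Bianchi, G. and Gruber, P.~M. (1987). Characterizations of ellipsoids. \emph{Arch. Math.} \textbf{49} 344--350.

\bibitem[Bor et al.(2021)]{BHJM}
Bor, G., Hern\'andez-Lamoneda, L., Jim\'enez-Desantiago, V. and Montejano, L. (2021). On the isometric conjecture of Banach. \emph{Geom. Topol.} \textbf{25} 2621--2642.

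\bibitem[Brunn(1889)]{brunn}
Brunn, H. (1889). \emph{\"Uber Curven ohne Wendepunkte}. Habilitationsschrift, M\"unchen.

\bibitem[Burton(1977)]{burton}
Burton, G.~R. (1977). Some characterisations of the ellipsoid. \emph{Israel J. Math.} \textbf{28} 339--349.

\bibitem[Eaton(1986)]{eaton}
Eaton, M.~L. (1986). A characterization of spherical distributions. \emph{J. Multivariate Anal.} \textbf{20} 272--276.

\bibitem[Gruber(2007)]{gruber}
Gruber, P.~M. (2007). \emph{Convex and Discrete Geometry}. Springer, Berlin.

\bibitem[Ivanov et al.(2023)]{IMN}
Ivanov, S., Mamaev, D. and Nordskova, A. (2023). Banach's isometric subspace problem in dimension four. \emph{Invent. Math.} \textbf{233} 1393--1425.

\bibitem[Kakutani(1939)]{kakutani}
Kakutani, S. (1939). Some characterizations of Euclidean space. \emph{Japan. J. Math.} \textbf{16} 93--97.

\bibitem[Larman(1974)]{larman}
Larman, D.~G. (1974). A note on the false centre problem. \emph{Mathematika} \textbf{21} 216--227.

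\bibitem[Montejano and Morales-Amaya(2007)]{MM}
Montejano, L. and Morales-Amaya, E. (2007). Shaken false centre theorem, I. \emph{Mathematika} \textbf{54} 41--46.

\bibitem[Morales-Amaya(2023)]{morales}
Morales-Amaya, E. (2023). Convex bodies with centrally symmetric sections. arXiv:2307.07624.

\bibitem[Olovjanishnikov(1941)]{olov}
Olovjanishnikov, S.~P. (1941). On a characterization of the ellipsoid (in Russian). \emph{U\v cen. Zap. Leningrad. Gos. Univ. Ser. Mat.} \textbf{83} 114--128.

\bibitem[Rogers(1965)]{rogers}
Rogers, C.~A. (1965). Sections and projections of convex bodies. \emph{Portugal. Math.} \textbf{24} 99--103.

\bibitem[Schneider(2014)]{schneider}
Schneider, R. (2014). \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press.

\bibitem[Zawalski(2026)]{zawalski}
Zawalski, B. (2026). On flat shadow boundaries from point light sources and the characterization of ellipsoids. arXiv:2603.29130.

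\end{thebibliography}
\end{document}
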